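\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1.2in,bottom=1.4in,left=1.3in,right=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\mcg}{Map}
\DeclareMathOperator{\tw}{tw}

\title[Quasi-isometric rigidity of big mapping class groups]{Quasi-isometric rigidity of big mapping class groups without nondisplaceable subsurfaces}
\author{Claude}
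\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quasi-isometric rigidity for the mapping class groups of tame, infinite type surfaces that have no nondisplaceable subsurface. If such a group has a well-defined and nontrivial quasi-isometry type, then every quasi-isometry from it to the mapping class group of any tame surface is a finite distance from an isomorphism induced by a homeomorphism. This completes the quasi-isometry classification for this class, which includes the ladder surface and realizes continuum many quasi-isometry types.

The main step is to show that quasi-isometries preserve the {\em cone} of curves lying to one side of a given curve. We recognize cones as separating sets in an ultrapower of the group, where subsurface projections can be infinitely far apart.
\end{abstract}

\maketitle

\section{Introduction}

Outside of a few cases of low complexity, every quasi-isometry of the mapping class group of a finite type surface is a bounded distance from a map induced by a homeomorphism \cite{BKMM,Ham}. For a surface of infinite type, one must first ask whether the group has a geometry at all. Following Rosendal \cite{Ros}, a subset of a Polish group is {\em coarsely bounded}, or {\em CB}, if it is bounded in each compatible left-invariant metric. We say that the group is {\em CB generated} if it has a CB identity neighborhood and a CB generating set. The word metrics of such generating sets are then all quasi-isometric. Mann and Rafi \cite{MR} determined which tame surfaces have CB generated mapping class groups, and which of these groups are themselves CB.

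They proposed this as the beginning of a classification up to quasi-isometry. That classification appears as Problem 2.46(b) in \cite{K3}; see also \cite[Problem 2]{Ros2} and the discussion in \cite{DHL}. Work so far has produced graph models \cite{SC,KS} and has studied particular invariants: asymptotic dimension \cite{GRV,KS}, hyperbolicity \cite{SC,BV}, divergence \cite{BQR} and the number of ends \cite{OQW}.

The subject divides according to whether the surface has a {\em nondisplaceable subsurface}, a finite type subsurface that meets all of its images under homeomorphisms. If it does, the group acts nonelementarily on a hyperbolic space \cite{HQR}, and many finite type techniques apply. Here we solve the classification problem in the other case.

\subsection{Main results}
Surfaces are connected, orientable and without boundary. We write $\mcg(\Sigma)$ for the mapping class group and $\mcg^\pm(\Sigma)$ for the extended one. We use the order on ends and the stable neighborhoods of \cite[Section 4]{MR}. A surface is {\em tame} if its maximal ends and their immediate predecessors have stable neighborhoods.

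\begin{definition}[Horbez--Qing--Rafi \cite{HQR}]
An {\em avenue surface} is a tame surface with no nondisplaceable subsurface whose mapping class group is CB generated but not CB.
\end{definition}

Schaffer-Cohen \cite{SC} showed that these are the tame surfaces with non-CB, CB generated mapping class group that are {\em translatable}, meaning that they are obtained by gluing copies of one surface in a bi-infinite row. The simplest examples are the ladder surface and the bi-infinite flute.

\begin{theorem}[\textbf{Quasi-isometric rigidity}]\label{thm:main}
Let $\Sigma$ be an avenue surface, and let $\Sigma'$ be any tame surface with CB generated mapping class group. Every quasi-isometry $\mcg(\Sigma)\to\mcg(\Sigma')$ is a finite distance from the map $g\mapsto fgf^{-1}$, for a homeomorphism $f\colon\Sigma\to\Sigma'$ that is unique up to isotopy.
\end{theorem}

Thus the quasi-isometry group of $\mcg(\Sigma)$ is $\mcg^\pm(\Sigma)$, and we have the following.

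\begin{corollary}[\textbf{Classification up to quasi-isometry}]
Let $\Sigma$ and $\Sigma'$ be tame surfaces with CB generated mapping class groups, and suppose that $\Sigma$ has no nondisplaceable subsurface. The two groups are quasi-isometric if and only if both are CB or $\Sigma$ is homeomorphic to $\Sigma'$.
\end{corollary}

There is also a statement for arbitrary groups.

\begin{theorem}[\textbf{Groups quasi-isometric to $\mcg(\Sigma)$}]\label{thm:groups}
Let $\Sigma$ be an avenue surface and $\Gamma$ a CB generated Polish group quasi-isometric to $\mcg(\Sigma)$. Then there is a continuous homomorphism $\Gamma\to\mcg^\pm(\Sigma)$ which is a quasi-isometry.
\end{theorem}

We do not compare two surfaces that both have nondisplaceable subsurfaces. Our proof uses in an essential way that an avenue surface has just two maximal ends.

\subsection*{Special case: countable end spaces}
The genus zero surfaces with end space $\omega^\alpha\cdot2+1$, for $\alpha$ a countable successor ordinal, are avenue surfaces. The homeomorphism groups of these end spaces are all quasi-isometric to one another \cite{DHL}. The mapping class groups behave in the opposite way.

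\begin{corollary}\label{cor:countable}
The quasi-isometry type of the mapping class group of each of these surfaces determines $\alpha$. Avenue surfaces with countable end space realize continuum many quasi-isometry types.
\end{corollary}

\subsection*{Key tool: cones}
We model $\mcg(\Sigma)$ by a graph $X(\Sigma)$ whose vertices are the curves separating the two maximal ends. It is a variant of the graphs of \cite{DFV,SC}. Most of the paper is devoted to the following statement.

\begin{theorem}\label{thm:graph}
Let $\Sigma,\Sigma'$ be avenue surfaces. Every $K$-quasi-isometry $X(\Sigma)\to X(\Sigma')$ is within distance $C(K)$ of the map induced by a homeomorphism, unique up to isotopy.
\end{theorem}

The vertices lying to one side of a given curve form a {\em cone}. In an ultrapower of $X(\Sigma)$, a cone separates curves whose projections to the opposite side are infinitely far apart. We show that the image of a cone under a quasi-isometry cannot separate two disjoint curves that are both far from it. This forces the image to contain cones, and a homological argument shows that it is a single cone. We thus obtain an isomorphism of partially ordered sets, from which we rebuild the surface.

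Detecting large projections through the connectivity of complements of balls in curve graphs is an idea of Rafi and Schleimer \cite{RS}. Our ordering of subsurfaces along a path follows \cite{MM2,Beh}, and Section \ref{sec:descent} is a descending link argument in the style of \cite{BB}.

\subsection*{Outline}
\begin{itemize}
\item Section \ref{sec:model} defines the graph $X(\Sigma)$, and Section \ref{sec:ultra} introduces its ultrapower.
\item Sections \ref{sec:labels} and \ref{sec:descent} contain the two main technical arguments.
\item Section \ref{sec:cones} combines them to show that quasi-isometries preserve cones.
\item Section \ref{sec:reconstruct} produces the homeomorphism.
\item Section \ref{sec:proofs} proves the results stated above.
\end{itemize}

\section{A graph model}\label{sec:model}

Let $\Sigma$ be an avenue surface. Fix a complete hyperbolic metric, and represent curves by geodesics unless stated otherwise. By \cite{SC}, $\Sigma$ is a union of copies $P_i$, $i\in\Z$, of a surface $P$ with two boundary circles. The copy $P_i$ lies between curves $\alpha_i$ and $\alpha_{i+1}$, and a homeomorphism $\tau$ takes each $P_i$ to $P_{i+1}$. Let $x_\pm$ be the limits of $\alpha_i$ as $i\to\pm\infty$. There are exactly two maximal ends \cite[Section 4.3]{HQR}. These must be $x_\pm$, since every other end has an infinite $\tau$-orbit.

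The ends that are maximal among the ends of $P$ are immediate predecessors of $x_\pm$, so they have stable neighborhoods. Every end of $P$ has a neighborhood that embeds in one of these, so by compactness there are finitely many maximal types in $P$. As in \cite[Proposition 4.7]{MR}, each forms a finite set or a Cantor set in $P$. We call the ends of $\Sigma$ belonging to types of the first kind {\em heavy}. We say that {\em genus is heavy} if $P$ has finite genus.

\subsection{Cuts}
A {\em cut} is a finite multicurve $m$ whose complement has two components, a neighborhood $L(m)$ of $x_-$ and a neighborhood $R(m)$ of $x_+$, with each curve of $m$ adjacent to both. We call these the left and right sides. A {\em meridian} is a connected cut. Write $m\le n$ if $L(m)\subset L(n)$. The closure of $L(n)-L(m)$ is then the {\em band} between $m$ and $n$. Disjoint meridians are comparable.

The cuts form a lattice $\calM(\Sigma)$. The left side of $m\wedge n$ is isotopic to the component of $L(m)\cap L(n)$ that is a neighborhood of $x_-$, and $m\vee n$ is described in the same way using right sides.

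\begin{convention}
Each statement has a mirror image, obtained by exchanging $x_-$ and $x_+$. We use these without comment.
\end{convention}

\subsection{Weights}
If genus is heavy, let $\Lambda$ be the quotient of $H_1(\Sigma;\Q)$ by the span of the separating curves. Otherwise let $\Lambda=0$. For a cut $m$, the images of $H_1(L(m))$ and $H_1(R(m))$ in $\Lambda$ are orthogonal complements for the intersection form. Let $V(m)$ be the direct sum of the first of these with the vector space on the heavy ends of $L(m)$. Define a pseudometric $\delta$ and a {\em height} $h$ on cuts by
\[
\delta(m,n)=\dim\frac{V(m)+V(n)}{V(m)\cap V(n)},\qquad
h(m)=\dim\frac{V(m)}{V(m)\cap V_0}-\dim\frac{V_0}{V(m)\cap V_0},
\]
where $V_0=V(\alpha_0)$. We have $|h(m)-h(n)|\le\delta(m,n)$, with equality when $m\le n$. In that case we call this number the {\em weight} of the band. For meridians it counts the heavy ends in the band, plus twice its genus if genus is heavy.

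A {\em piece} is a subsurface, other than a disk, that is bounded by one separating curve and contains neither of $x_\pm$. Its weight is counted in the same way, and a {\em token} is a piece of weight 1 or 2. Given a meridian $b$, a piece $\Delta\subset L(b)$ and an arc from $b$ to $\Delta$, which we call a {\em tether}, the band sum of $b$ and $\partial\Delta$ is a meridian $b-\Delta<b$. We define $b+\Delta$ similarly when $\Delta\subset R(b)$.

\begin{definition}
The graph $X=X(\Sigma)$ has the meridians as vertices. Distinct meridians $a,b$ are adjacent if they are comparable and $\delta(a,b)\le2$. We denote its metric by $d$.
\end{definition}

Any two meridians have a common upper bound, and a band can be sliced into bands containing one heavy end or handle each. So $X$ is connected, and
\begin{equation}\label{eq:dist}
\delta(a,b)\le2d(a,b)\ \text{ always},\qquad d(a,b)\le\delta(a,b)+1\ \text{ if } a\le b.
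\end{equation}
The second bound is realized by a monotone path. Also, joining the components of a cut $m$ along arcs in $L(m)$ gives a meridian $a\le m$ with
\begin{equation}\label{eq:below}
\delta(a,m)\le\delta(m,b)\quad\text{for every meridian } b\ge m.
\end{equation}
Indeed, if $m$ has $k$ components and genus is heavy, then the left side is $k-1$ and the right side is at least $k-1$. Otherwise the left side is zero.

\begin{proposition}\label{prop:model}
The orbit map $\mcg(\Sigma)\to X$ is a quasi-isometry.
\end{proposition}

\begin{proof}
Let $G$ be the subgroup, of index at most two, that fixes $x_\pm$. It is transitive on meridians, and the stabilizer $G_0$ of $\alpha_0$ is CB \cite[Section 3]{SC}. By \cite[Lemma 2.5]{SC}, it suffices to show that the elements of $G$ moving $\alpha_0$ a distance at most one form a CB set.

Consider a band between meridians that contains a copy of $P$. In its end space, choose disjoint stable neighborhoods of all the heavy ends and of one end of each maximal Cantor type. By \cite[Lemma 4.18]{MR}, every remaining end has a small neighborhood that can be added to one of these without changing its homeomorphism type. By compactness, the end space is determined by the number of heavy ends of each type. The genus is either infinite or bounded by the weight. Thus there are finitely many such bands of each weight, up to homeomorphism.

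Suppose $g\in G$ and $d(\alpha_0,g\alpha_0)\le1$. After inverting $g$, we may assume $g\alpha_0\ge\alpha_0$. The band between $\alpha_0$ and $g\alpha_1$ has bounded weight and contains $gP_0$. So this pair of curves lies in one of finitely many $G$-orbits, and $g\tau\in G_0FG_0$ for a fixed finite set $F$.
\end{proof}

If $P$ had weight zero, $X$ would have diameter at most two. So $P$ has positive weight, and every neighborhood of $x_\pm$ contains tokens. Conversely, the proof shows that a tame surface built in this way, with $x_\pm$ its only maximal ends and $P$ of positive weight, is an avenue surface.

\section{Cones in the ultrapower}\label{sec:ultra}

Fix a nonprincipal ultrafilter on $\N$. An {\em internal} curve, subsurface or mapping class is a sequence of ordinary, or {\em standard}, ones, up to agreement on a set in the ultrafilter. First-order statements transfer from standard objects to internal ones. Numerical invariants now take values in the ultrapower of $\Z$, and a value is {\em finite} if it is bounded by a standard integer.

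Let $\calX$ be the graph of internal meridians at finite distance from $\alpha_0$. We do not rescale the metric. Paths in $\calX$ always have finite length, and neighborhoods have finite radius. An internal cut is {\em finite} if it lies between two vertices of $\calX$. By \eqref{eq:below}, a cut that is comparable to a finite cut and at finite $\delta$-distance from it is finite. The upward and downward {\em cones} with apex a finite cut $m$ are
\[
U_m=\{u\in\calX: u\ge m\},\qquad D_m=\{u\in\calX:u\le m\}.
\]
By \eqref{eq:dist}, a neighborhood of $U_m$ has bounded intersection with any neighborhood of $D_m$.

\subsection{Gates}
A {\em gate} is an internal, connected, finite type subsurface $Y$ whose boundary consists of disjoint cuts $m^-<m^+$, its {\em bottom} and {\em top}, together with curves bounding pieces. We require $Y$ to contain two disjoint nonperipheral curves. Neither $m^\pm$ nor the complexity of $Y$ need be finite. If one of $m^-<m^+$ is a meridian and the band has weight at least 10, then there is a gate with this bottom and top.

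A cut {\em meets} $Y$ if it cannot be isotoped off the interior of $Y$, and {\em misses} $Y$ otherwise. For cuts that meet $Y$, let $d_Y(m,n)$ be the diameter of the union of their subsurface projections to the curve graph $\calC(Y)$. We use three facts.
\begin{enumerate}
\item[(Y1)] A cut $n$ misses $Y$ if and only if $n\ge m^+$ or $n\le m^-$.
\item[(Y2)] If $m$ and $n$ meet $Y$ and are comparable, then $d_Y(m,n)\le3$. If they meet $Y$ and have finite intersection number, then $d_Y(m,n)$ is finite.
\item[(Y3)] Given finitely many cuts that meet $Y$, there is an internal pure mapping class $g$ supported on $Y$ such that $d_Y(gm,n)$ is infinite for all $m,n$ among them.
\end{enumerate}
For (Y1), if $Y\subset L(n)$ then the connected set $R(n)$ lies in the component of $\Sigma-Y$ containing $x_+$. For (Y2), see \cite[Section 2]{MM2} and \cite[Section 2]{MR}; the bounds do not depend on $Y$. For (Y3), take a high power of a pseudo-Anosov \cite{MM1}. Such a $g$ preserves $\le$ and $\delta$, and fixes the cuts that miss $Y$. If $m^+$ or $m^-$ is finite, $g$ is an isometry of $\calX$.

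\begin{lemma}\label{lem:hide}
Let $m,n_1,\dots,n_k$ be finite cuts with $n_i\not\le m$ for all $i$. There is a vertex $u>m$ with the following property: every finite sequence of finite cuts from $u$ to some $n_i$, with consecutive terms comparable, contains a cut $\le m$.
\end{lemma}

\begin{proof}
Let $Y$ be a gate with bottom $m$ and top at infinite height. A finite cut misses $Y$ exactly when it is $\le m$. Use (Y3) to find a vertex $u>m$ with every $d_Y(u,n_i)$ infinite, and apply (Y2).
\end{proof}

\begin{lemma}\label{lem:cones}
Let $m$ be a finite cut.
\begin{enumerate}
\item If $U_m$ lies in a neighborhood of a finite union of cones, then one of these is an upward cone $U_n$ with $n\le m$.
\item For every vertex $w>m$ there is a vertex $u>m$ such that $w\wedge w'=m$ for all $w'\in U_u$.
\item If $v\not\le u$ are vertices, there are vertices $v_1\le v$ and $u_1\ge u$ such that no vertex of $D_{v_1}$ is $\le$ a vertex of $U_{u_1}$.
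\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, apply Lemma \ref{lem:hide} to the apexes $n_i$ of the upward cones, to get $u$. Let $r$ be the radius of the neighborhood. A vertex $z\ge u$ of sufficiently large height is farther than $r$ from the downward cones. So it is within $r$ of some $z'\in U_{n_i}$, by a path that stays above height $h(m)$. The sequence $u,z,\dots,z',n_i$ contradicts the choice of $u$.

(2) Apply Lemma \ref{lem:hide} with $n_1=w$, and consider the sequence $u,\,w',\,w\wedge w',\,w$.

(3) By the mirror of Lemma \ref{lem:hide}, there is $v_1<v$ such that every sequence from $v_1$ to $u$ contains a cut $\ge v$. Hence no vertex of $D_{v_1}$ is $\le u$. Now apply Lemma \ref{lem:hide} with $m=u$ and $n_1=v_1$, to get $u_1$. If $v'\le u'$ with $v'\in D_{v_1}$ and $u'\in U_{u_1}$, the sequence $u_1,u',v',v_1$ gives a contradiction.
\end{proof}

\section{Comparable curves lie on the same side of a wall}\label{sec:labels}

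Let $\Sigma'$ be a second avenue surface, with graphs $X'$ and $\calX'$. Until the end of Section \ref{sec:cones}, we fix maps $\varphi\colon X\to X'$ and $\psi\colon X'\to X$ that are quasi-isometries with both constants equal to $K\ge1$, and whose compositions are within $K$ of the identity. They extend to $\calX$ and $\calX'$ with the same constants. To {\em fill in} the image of a path means to join the images of consecutive vertices by geodesics.

Let $Y$ be a gate in $\Sigma$ whose bottom $e$ and top $w$ are meridians, at least one of them finite. The set $W$ of vertices of $\calX$ missing $Y$ is called a {\em wall}. It is $U_w$, $D_e$ or $U_w\cup D_e$. Two vertices outside $W$ have the same {\em label} if their $d_Y$-distance is finite. By (Y2), the label is constant along a path that avoids $W$. The label of $y\in\calX'$ means the label of $\psi(y)$.

\begin{proposition}\label{prop:labels}
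There is $\rho=\rho(K)$ with the following properties for every wall $W$. Call $y\in\calX'$ {\em deep} if $d(\psi y,W)>\rho$.
\begin{enumerate}
\item Comparable deep vertices have the same label.
\item For each $z\in\calX'$ there is a finite $H$ such that $U_m$ contains a deep vertex whenever $m\le z$ is a finite cut with $\delta(m,z)>H$.
\end{enumerate}
\end{proposition}

To prove this, we construct directions in $\calX'$ that behave like Morse geodesics. The image of a wall cannot follow such a direction, and these directions come in connected families.

\subsection{Chains}
\begin{definition}
Let $O\subset\calX'$ be a finite set and let $k,T$ be standard integers. A {\em $(k,T)$-chain} relative to $O$ is a sequence $b_0,\dots,b_k\in\calX'$ with $d(b_i,b_{i+1})\le3$, together with gates $Y_0,\dots,Y_{k-1}$ in $\Sigma'$, such that:
\begin{itemize}
\item $b_i$ is the top of $Y_i$ for even $i$ and the bottom for odd $i$, and the band between the bottom and top of $Y_i$ has weight greater than $T$;
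\item $b_{i+1}$ meets $Y_i$, and $d_{Y_i}(o,b_{i+1})>T$ for each $o\in O\cup\{b_0,\dots,b_i\}$ that meets $Y_i$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:cross}
Let $M\ge1$ and $T\ge20Mk$. For a $(k,T)$-chain, $o\in O$ and $j\le k$, we have the following.
\begin{enumerate}
\item $d(o,b_j)\ge j-1$, and $d(b_l,b_j)\ge j-l-1$ for $l<j$.
\item If $j\ge12$, every path from $o$ to $b_j$ of length at most $Mj$ passes within $8M+7$ of some $b_i$ with $j/3\le i\le2j/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be a path from $o$ to $b_j$ of length at most $Mk$. Heights on $\gamma$ differ from each $h(b_i)$ by less than $T$. So by (Y1), a vertex of $\gamma$ that misses $Y_i$ is $\ge b_i$ if $i$ is even, and $\le b_i$ if $i$ is odd.

Let $t_i$ be the first time that $\gamma$ misses $Y_i$. By (Y2), $t_{j-1}$ exists. If $t_{i+1}$ exists, then $\gamma(t_{i+1})$ is comparable to $b_{i+1}$, so by (Y2) again $t_i$ exists and $t_i\le t_{i+1}$. No vertex of $\gamma$ misses both $Y_i$ and $Y_{i+1}$, because $b_{i+1}$ meets $Y_i$. Thus $t_0<\dots<t_{j-1}$. This gives the first bound in (1). The second follows in the same way, using the gates $Y_l,\dots,Y_{j-1}$.

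For (2), some $i\in[j/3,2j/3]$ has $t_{i+1}-t_i\le4M$. Say $i$ is even. Then $\gamma(t_i)\ge b_i$ and $\gamma(t_{i+1})\le b_{i+1}$, so
\[
0\le h(\gamma(t_i))-h(b_i)\le h(\gamma(t_{i+1}))+8M-h(b_{i+1})+6\le8M+6.
\]
Now apply \eqref{eq:dist}.
\end{proof}

From now on, $O$ contains the images under $\varphi$ of whichever of $e,w$ are finite.

\begin{lemma}[Long chains leave the wall]\label{lem:leave}
Let $r$ and $\rho_1$ be finite. Suppose that $k$ is large in terms of $K,r,\rho_1$, and that $T$ is large in terms of $K,k$. Then $d(\psi b_k,W)>\rho_1$ for every $(k,T)$-chain with $b_0$ within $r$ of each of these images.
\end{lemma}

\begin{proof}
Suppose that $\psi b_k$ is within $\rho_1$ of some $x\in U_w$; the case of $D_e$ is symmetric. For large $k$, there is a monotone path from $w$ to $x$ whose length is at most $k$ times a constant depending only on $K$. By Lemma \ref{lem:cross}(1), the points $\psi b_i$ with $k/3\le i\le2k/3$ are at distance at least $k/(4K)$ from $w$ and from $x$.

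Let $s=\lfloor k/(8K)\rfloor$. Choose $s$ disjoint tokens lying to the left of $w$ and of every $\psi b_i$. Join them to $x$ by disjoint tethers that cross each vertex of the monotone path once. Form a new path from $w$ to $x$ as follows. Subtract the tokens from $w$ one at a time, follow the monotone path with all the tokens subtracted, and then restore them one at a time.

A vertex in the first or third part is within $s$ of $w$ or $x$. A vertex in the second part has all the tokens on its right, so its $\delta$-distance from each $\psi b_i$ is at least $s$. Hence the new path stays at distance at least $s/2$ from $\psi b_i$ for $k/3\le i\le2k/3$.

Apply $\varphi$, fill in, and prolong to $b_k$. We get a path from $\varphi(w)$ to $b_k$ of length at most $Mk$, where $M=M(K)$. Its distance from those $b_i$ tends to infinity with $k$. This contradicts Lemma \ref{lem:cross}(2).
\end{proof}

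\begin{lemma}[Chains do not return to the wall]\label{lem:stay}
There are $\rho\ge\rho_1\ge4K$, depending only on $K$, with the following property. Suppose that $d(\psi b_0,W)>\rho$, that $O$ contains $\varphi(q)$ for a point $q\in W$ nearest to $\psi b_0$, and that $T$ is large in terms of $K,k$. Then $d(\psi b_i,W)>\rho_1$ for all $i$, and all the $b_i$ have the same label.
\end{lemma}

\begin{proof}
Consecutive points $\psi b_i$ are within $4K$ of each other, so the second assertion follows from the first. Let $j$ be the first index with $d(\psi b_j,W)\le\rho_1$. Then
\[
\rho<d(q,\psi b_0)\le\rho_1+4Kj.
\]
By choosing $\rho$ after $\rho_1$, we may assume that $j$ is as large as we like compared with $\rho_1$ and $K$. There is then a path $\sigma$ of length at most $(8K+2)j$ from $q$, through $\psi b_0,\dots,\psi b_j$, to a point $q'\in W$.

By (Y3), choose $g$ supported on $Y$ so that each vertex of $g\sigma$ either lies in $W$ or has a label different from that of $\psi b_0,\dots,\psi b_{j-1}$. The path $g\sigma$ still joins $q$ to $q'$. Apply $\varphi$, fill in, and prolong to $b_j$. This gives a path from $\varphi(q)$ to $b_j$ of length at most $Mj$, where $M=M(K)$. By Lemma \ref{lem:cross}(2), it passes within $8M+7$ of some $b_i$ with $i\le2j/3$. By Lemma \ref{lem:cross}(1), this does not happen on the prolongation, whose length is bounded in terms of $\rho_1$ and $K$.

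Hence $\psi b_i$ is within some $\rho_2=\rho_2(K)$ of a vertex of $g\sigma$. A geodesic to this vertex must meet $W$, so $d(\psi b_i,W)\le\rho_2$. If we choose $\rho_1\ge\rho_2$, this contradicts the choice of $j$.
\end{proof}

\subsection{Connected families of chains}
We use two facts about finite type surfaces. First, complements of balls in the curve graph of a sphere with at least seven holes are connected, since Wright \cite[Theorem 1.1]{Wri} shows that its metric spheres are. Second, any two arcs joining the same two distinct boundary components are connected by a sequence of such arcs with consecutive terms disjoint. A unicorn path \cite{HPW} provides one.

\begin{lemma}\label{lem:family}
Let $\Pi_0$ be a monotone path from $y$ to $y'$ in $\calX'$. For all $O,k,T$ there is a path $\Pi_k$ in $\calX'$, each vertex of which is the last term of a $(k,T)$-chain starting on $\Pi_0$. The chains for its first and last vertices start at $y$ and $y'$.
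\end{lemma}

\begin{proof}
Choose an internal planar subsurface $S$ containing $\Pi_0$, with these boundary curves:
\begin{itemize}
\item two meridians, infinitely far below and above $\Pi_0$ in height;
\item one curve in each band between consecutive vertices of $\Pi_0$;
\item on each side of $\Pi_0$, the boundaries of $2k+7$ tokens and of one further piece.
\end{itemize}
As $S$ has finitely many boundary components, we may identify it with a standard surface in such a way that the curves of $\Pi_0$ are standard. We use only standard curves and mapping classes of $S$, so the paths we construct have finite length.

We build paths $\Pi_i$ in $S$ inductively. For $b$ on $\Pi_i$, let $Z(b)$ be the part of $S$ to the left of $b$ if $i$ is even, and to the right of $b$ if $i$ is odd. This is a gate. Call a curve $c$ {\em far} in $Z(b)$ if it meets $Z(b)$, and $d_{Z(b)}(o,c)>T$ for each $o\in O\cup\Pi_0\cup\dots\cup\Pi_i$ that meets $Z(b)$. This excludes only a bounded subset of the standard curve graph of $Z(b)$.

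Each vertex of $\Pi_{i+1}$ will be given a {\em parent} $b$ on $\Pi_i$, at distance at most 3, such that it is far in $Z(b)$. The first and last vertices will have the first and last vertices as parents. The ancestors of a vertex of $\Pi_k$ then form the required chain.

Say $i$ is even. Take two of the left-hand tokens, $\Delta_1$ and $\Delta_2$, that have not been used at earlier steps. They lie to the left of every vertex of $\Pi_i$. Let $\calT(b)\subset\calX'$ be the graph whose vertices are the meridians $b-\Delta_1$, $b-\Delta_2$ and $b-\Delta_1-\Delta_2$, formed using all tethers in $Z(b)$. Each vertex of the third kind is joined to the vertices of the first two kinds above it. This graph is connected. Indeed, two disjoint tethers to $\Delta_1$ are both disjoint from some tether to $\Delta_2$, so the fact about arcs applies.

The pure mapping class group of $Z(b)$ acts on $\calT(b)$ and on $\calC(Z(b))$ with finitely many orbits of edges, and curve stabilizers are finitely generated. So we can assign equivariantly to each curve $c$ a connected subgraph of $\calT(b)$, at bounded distance from $c$ in $\calC(Z(b))$, such that the subgraphs of disjoint curves intersect. We may take it to contain $c$ when $c\in\calT(b)$. By Wright's theorem, there is therefore a ball in $\calC(Z(b))$ with the following property: any two vertices of $\calT(b)$ outside the ball are joined in $\calT(b)$ by a path of far vertices. Call the vertices outside this ball {\em very far}.

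Now let $b<b'$ be an edge of $\Pi_i$. Choose $c'\in\calT(b')$ with $d_{Z(b')}(b,c')$ so large that every vertex of $\calT(b')$ at this distance from $b$ is very far. Join $c'$ in $\calT(b')$ to a vertex $b'-\Delta_1$ whose tether crosses $b$ once, and then step to the adjacent vertex $b-\Delta_1\in\calT(b)$. Every vertex of this path is within 3 of $b$. It also has $\Delta_1$ or $\Delta_2$ on its right, so it meets $Z(b)$.

Apply to this path a high power of a pure pseudo-Anosov on $Z(b)$. This map fixes $b$ and $b'$ and preserves $\calT(b)$ and $\calT(b')$. We obtain a path of vertices that are far in $Z(b)$, from a very far vertex of $\calT(b')$ to a very far vertex of $\calT(b)$. Give these vertices the parent $b$.

Finally, join the paths obtained from consecutive edges by paths of far vertices in the graphs $\calT(b)$, with parent $b$. Begin and end in the graphs of the first and last vertices of $\Pi_i$. The result is $\Pi_{i+1}$.
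\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:labels}]
Take $\rho$ and $\rho_1$ from Lemma \ref{lem:stay}.

(1) Let $y\le y'$ be deep, and join them by a monotone path $\Pi_0$. Add to $O$ the images under $\varphi$ of points of $W$ nearest to $\psi y$ and $\psi y'$. Choose $k$ and then $T$ large, and apply Lemma \ref{lem:family}. By Lemma \ref{lem:leave}, $\psi(\Pi_k)$ stays farther than $\rho_1$ from $W$, so the label is constant on $\Pi_k$. By Lemma \ref{lem:stay}, the endpoints of $\Pi_k$ have the labels of $y$ and $y'$.

(2) Let $b_{-1}=z$ and $b_0=z+\Delta$ for a token $\Delta$. Choose $k$ and $T\ge10$ by Lemma \ref{lem:leave}, with $\rho$ in place of $\rho_1$, and set $H=T$. Given $m$, we build a chain inside $U_m$. For even $i$, let $Y_i$ have top $b_i$ and bottom $m$. For odd $i$, let $Y_i$ have bottom $b_i$ and top at infinite height. Put $b_{i+1}=g_ib_{i-1}$, where $g_i$ is supported on $Y_i$ and is given by (Y3). Then $b_{i+1}$ is adjacent to $b_i$ and lies above $m$. The vertex $b_k$ is deep.
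\end{proof}

\section{Pushing cycles down}\label{sec:descent}

The {\em order complex} of a partially ordered set has the finite totally ordered subsets as simplices. The graph $\calX$ lies in the order complex of the finite cuts.

\begin{lemma}\label{lem:descent}
Let $\sigma$ be a $1$-cycle, with coefficients in $\Z/2$, in the order complex of the finite cuts. For every finite $N$, it is homologous to a cycle whose vertices have height less than $N$ and lie below vertices of $\sigma$.
\end{lemma}

\begin{proof}
It suffices to lower the maximal height $H$. There are finitely many cuts of height $H$ that are meets of sets of vertices of $\sigma$. List them so that larger cuts come first. We remove them from the cycle in this order.

Let $v$ be the next one, so that no vertex of the cycle is greater than $v$. Write the cycle as a sum of loops that each pass through $v$ at most once, and consider such a loop $v,z_1,\dots,z_k,v$. Then $z_1,z_k<v$, and no $z_i$ is $\ge v$. We will join $z_1$ to $z_k$ through finite cuts less than $v$, each of which has height less than $H$ or equals some $z_i\wedge v$. Substituting this path for $z_k,v,z_1$ does not change the homology class, because $v$ cones it off. Any new vertex of height $H$ comes later in our list, so this will finish the proof.

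Let $\Omega_i$ be the component of $L(z_i)\cap L(v)$ that is a neighborhood of $x_-$. We first choose a finite cut $b_i<v$ whose left side has a representative $L_i$ with $\Omega_i\subset L_i\subset L(v)$. If $h(z_i\wedge v)=H$, let $b_i=z_i\wedge v$ and $L_i=\Omega_i$. Otherwise $V(z_i\wedge v)\ne V(v)$. The complement of $\overline{\Omega_i}$ is connected and contains $R(v)$, and there are two possibilities.
\begin{itemize}
\item This complement contains a heavy end of $L(v)$. Then it contains a token around that end, and a tether from $v$ to the token.
\item The image of its first homology in $\Lambda$ is larger than that of $R(v)$. Then it contains a properly embedded arc of $L(v)$ that does not separate $L(v)$. Indeed, its homology relative to $R(v)$ is generated by embedded arcs, and separating arcs add nothing to the image in $\Lambda$.
\end{itemize}
Remove the tethered token, or a neighborhood of the arc, from $L(v)$ to obtain $L_i$. The resulting cut $b_i$ is finite and has height less than $H$.

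We have $z_1\le b_1$ and $z_k\le b_k$, so it remains to join $b_i$ to $b_{i+1}$. Say $z_i\le z_{i+1}$, so that $\Omega_i$ lies in both $L_i$ and $L_{i+1}$. If $z_i\le v$, pass through $z_i=z_i\wedge v$. Otherwise the frontier of $\Omega_i$ contains a segment of $v$. Choose a token in $\Omega_i$, and a tether in $\Omega_i$ from this segment to the token. Removing them from $L_i$, $L(v)$ and $L_{i+1}$ gives finite cuts $b_i'$, $v'$ and $b'_{i+1}$ of height less than $H$, with
\[
b_i>b_i'\le v'\ge b'_{i+1}<b_{i+1}.\qedhere
\]
\end{proof}

\section{Quasi-isometries preserve cones}\label{sec:cones}

\begin{lemma}\label{lem:contain}
There is $c=c(K)$ such that, for every $w\in\calX$, there is a vertex $v\in\calX'$ within $c$ of $\varphi(w)$ for which $\psi(U_v)$ or $\psi(D_v)$ lies in the $c$-neighborhood of $U_w$.
\end{lemma}

\begin{proof}
Take a gate with top $w$ and bottom at infinite depth, so that $W=U_w$. Choose a vertex $x<w$ for which $\delta(x,w)$ exceeds $2(\rho+K)$ by at most 2. By (Y3), there is $x'<w$ of the same height with a different label. Then $\varphi(x)$ and $\varphi(x')$ are deep, have different labels, and are joined by a path $v_0,\dots,v_n$ of length bounded in terms of $K$.

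Suppose that every $U_{v_i}$ and every $D_{v_i}$ contains a deep vertex. By Proposition \ref{prop:labels}(1), all deep vertices in $U_{v_i}\cup D_{v_i}$ then have the same label. The same proposition shows that this label agrees for $v_i$ and $v_{i+1}$, since these vertices are comparable. This is a contradiction. So one of these cones has no deep vertex.
\end{proof}

For a finite cut $m$ of $\Sigma$, let $\calK^+(m)$ be the set of cones in $\calX'$, with apex a vertex, whose image under $\psi$ lies in some neighborhood of $U_m$. Define $\calK^-(m)$ in the same way using $D_m$. We record two consequences of Lemma \ref{lem:contain}.
\begin{enumerate}
\item[(K1)] Every point of $\varphi(U_m)$ is within $c$ of the apex of a cone in $\calK^+(m)$.
\item[(K2)] For each $C\in\calK^+(m)$, there is a vertex $w>m$ such that $\varphi(U_w)$ lies in a neighborhood of $C$.
\end{enumerate}
For (K2), apply Lemma \ref{lem:contain} with $\varphi$ and $\psi$ exchanged. The cone obtained lies in a neighborhood of $U_m$, so it is contained in $U_m$ by Lemma \ref{lem:cones}(1).

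\begin{proposition}\label{prop:compare}
Let $C^+\in\calK^+(m)$ and $C^-\in\calK^-(m)$. Then one of these is an upward cone $U_u$, the other is a downward cone $D_v$, and $v\le u$.
\end{proposition}

\begin{proof}
It is enough to show that the cones point in opposite directions, and that some vertex of the downward one is $\le$ some vertex of the upward one. That statement then applies to all subcones, and Lemma \ref{lem:cones}(3) gives $v\le u$.

By (K2), choose vertices $e<m<w$ such that $\varphi(U_w)$ and $\varphi(D_e)$ lie in neighborhoods of $C^+$ and $C^-$. Lower $e$ so that $\delta(e,w)$ is large compared with $\rho$ and $K$, and consider the wall $W=U_w\cup D_e$. The vertices of $\calX'$ that are not deep lie in a neighborhood of $C^+\cup C^-$. So by Lemma \ref{lem:cones}(1), a cone with no deep vertex is contained in $C^+$ or in $C^-$. We call its apex, a finite cut, {\em positive} or {\em negative} accordingly. A cut that is neither is {\em ordinary}.

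Suppose that a positive cut is comparable or equal to a negative one. The two cones point in opposite directions, since otherwise they would share a subcone, whose image would lie in neighborhoods of both $U_m$ and $D_m$. A vertex below both cuts and a vertex above both then give what we need.

Suppose instead that this never happens. We derive a contradiction, assuming by symmetry that $C^+$ is an upward cone.

\medskip\noindent\textbf{A cocycle.}
An ordinary cut has deep vertices both above and below it. By Proposition \ref{prop:labels}(1), these all have one label, which we assign to the cut. Comparable ordinary cuts have the same label.

Fix a vertex $x$ between $e$ and $w$, about halfway up in height. Let $\epsilon(n)\in\Z/2$ be 1 if $n$ is ordinary and has the label of $x$, and 0 otherwise. For comparable finite cuts $n,n'$ of $\Sigma'$, put
\[
\chi(n,n')=\begin{cases}\epsilon(n)+\epsilon(n')&\text{if $n$ or $n'$ is positive,}\\0&\text{otherwise.}\end{cases}
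\]
On a simplex with no negative vertex, $\chi$ is the coboundary of $\epsilon$. On a simplex with no positive vertex, it is zero. Every simplex is of one of these kinds, so $\chi$ is a cocycle on the order complex.

By Proposition \ref{prop:labels}(2), a cut lying sufficiently far below a given vertex of $\calX'$ is not positive. So by Lemma \ref{lem:descent}, $\chi$ vanishes on every loop in $\calX'$.

\medskip\noindent\textbf{A loop.}
By (Y3), there is a vertex $x'$ between $e$ and $w$ with the same height as $x$ and a different label. Go monotonically from $x$ up to $w$ and down to $x'$; this path stays far from $D_e$. Return from $x'$ to $x$ through $e$; this path stays far from $U_w$. Apply $\varphi$ and fill in, to get a loop in $\calX'$ made of two halves.

If a vertex $y\in\calX'$ is positive, then $\psi(y)$ is within $\rho$ of $U_w$. Indeed, its cone is connected and has no deep vertex, so the image of this cone lies entirely within $\rho$ of $U_w$ or entirely within $\rho$ of $D_e$. The second is impossible for a subcone of $C^+$. In the same way, a negative vertex maps within $\rho$ of $D_e$.

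So the first half of the loop has no negative vertex, and $\chi$ sums on it to $\epsilon(\varphi x)+\epsilon(\varphi x')=1$. The second half has no positive vertex, and $\chi$ vanishes on it. This is the desired contradiction.
\end{proof}

Thus all cones in $\calK^+(m)$ point in the same direction. Since $\calK^+(m')\subset\calK^+(m)$ when $m\le m'$, this direction does not depend on $m$. After renaming the two maximal ends of $\Sigma'$ if necessary, we assume that it is upward.

\begin{theorem}\label{thm:order}
There is an order isomorphism $\Phi\colon\calM(\Sigma)\to\calM(\Sigma')$ such that $\varphi(U_m)$ and $\varphi(D_m)$ lie in the $c$-neighborhoods of $U_{\Phi(m)}$ and $D_{\Phi(m)}$, for every $m$.
\end{theorem}

\begin{proof}
First let $m$ be any finite cut. Choose $U_{u_1}\in\calK^+(m)$, and use (K2) to find $w_1>m$ with $\varphi(U_{w_1})$ in a neighborhood of $U_{u_1}$. Let $w>m$ be the vertex that Lemma \ref{lem:cones}(2) gives for $w_1$. Choose $U_{u_2}\in\calK^+(w)$, and use (K2) again to find $w_2>w$ with $\varphi(U_{w_2})$ in a neighborhood of $U_{u_2}$. Then $w_1\wedge w_2=m$.

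Put $n=u_1\wedge u_2$. By Proposition \ref{prop:compare}, every cone in $\calK^-(m)$ has apex $\le n$. So $n$ is finite, and by (K1), $\varphi(D_m)$ lies within $c$ of $D_n$. Now exchange $\varphi$ and $\psi$. Both $U_{w_1}$ and $U_{w_2}$ belong to $\calK^+(n)$, so every cone in $\calK^-(n)$ is downward with apex $\le w_1\wedge w_2=m$. Hence $\psi(D_n)$ lies within $c$ of $D_m$.

The mirror argument gives a finite cut $n'$ with $\varphi(U_m)$ within $c$ of $U_{n'}$, and $\psi(U_{n'})$ within $c$ of $U_m$. It is the join of two apexes of cones in $\calK^-(m)$, so $n'\le n$. By Proposition \ref{prop:compare}, every vertex of $D_n$ is $\le$ every vertex of $U_{n'}$. By Lemma \ref{lem:cones}(2), $n$ is a join of two of the former, and $n'$ is a meet of two of the latter. So $n=n'$. We call this cut $\Phi(m)$. By Lemma \ref{lem:cones}(1), it is the only finite cut satisfying our four inclusions, and $\Phi$ is an order isomorphism between the sets of finite cuts.

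It remains to see that $\Phi(m)$ is standard when $m$ is; the same argument applies to $\Phi^{-1}$. Choose a standard $R_0$ such that $\Phi(m)$ lies between two vertices in the $R_0$-ball about the basepoint. For $R\in\N$, let $\calM_R$ be the set of standard cuts that have this property and satisfy the four inclusions on the $R$-balls about the basepoints of $X$ and $X'$. These sets decrease with $R$, and are nonempty by transfer. Every sequence $n_R\in\calM_R$ defines a finite cut satisfying the four inclusions, and this cut must be $\Phi(m)$. So the sets $\calM_R$ cannot all have two elements. They eventually consist of one standard cut, which is $\Phi(m)$.
\end{proof}

\section{Reconstructing the surface}\label{sec:reconstruct}

In this section all objects are standard.

\begin{proposition}\label{prop:reconstruct}
Every order isomorphism $\Phi\colon\calM(\Sigma)\to\calM(\Sigma')$ is induced by a homeomorphism, unique up to isotopy.
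\end{proposition}

\begin{proof}
We describe the curve graph in terms of the order.

\subsection*{Step 1: Meridians}
A cut $m$ is a meridian if and only if no interval $[m,m']$ has exactly four elements.

If $m$ is a meridian, the band is connected. A cut strictly between $m$ and $m'$ then has a component that is nonperipheral in the band, and twisting produces infinitely many such cuts. If $m$ is disconnected, then $R(m)$ has infinite genus. Attach to two different components of $m$ disjoint arcs in $R(m)$, running over different handles. The resulting band consists of two pairs of pants and some annuli, and its interval has four elements.

\subsection*{Step 2: Arcs across a band}
Let $a<b$ be meridians. A {\em rung} is an embedded arc $\ell$ from $a$ to $b$ in the band, up to isotopy with endpoints free to slide. The complement in the band of a neighborhood of $a\cup\ell\cup b$ is a piece $\Delta$. Let $A_\ell$ be the set of cuts in $[a,b]$ that have a representative in the band crossing $\ell$ once.

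If $\Delta$ is a punctured disk, there is only one rung and $[a,b]=\{a,b\}$. Otherwise, surgery of $a$ along an essential arc of $\Delta$ gives a cut $x\in A_\ell$ that crosses $\partial\Delta$. In this case,
\begin{equation}\label{eq:rung}
A_\ell\subset A_{\ell'}\quad\text{implies}\quad\ell=\ell'.
\end{equation}
Indeed, if $\ell'\neq\ell$, then $\ell'$ crosses $\partial\Delta$. Twisting $x$ many times about $\partial\Delta$ gives an element of $A_\ell$ that has large intersection number with $\ell'$.

For a cut $n\le b$ with $n\not\ge a$, set
\[
A(n)=\{x\in[a,b]:x=a\vee(x\wedge n)\}.
\]
The connected set $R(n)$ contains $b$ and meets $L(a)$, so it contains a rung $\ell$. The interior of $\ell$ is disjoint from $L(a)\cup L(x\wedge n)$. It therefore lies in the component of $R(a)\cap R(x\wedge n)$ that represents the right side of $a\vee(x\wedge n)$. Hence $A(n)\subset A_\ell$.

Conversely, given $\ell$, let $n=b-\Delta_0$, where $\Delta_0\subset L(a)$ is a token whose tether crosses the band along $\ell$. For $x\in A_\ell$ we have $x-\Delta_0\le x\wedge n$ and $a\vee(x-\Delta_0)=x$. So $A_\ell\subset A(n)$. By \eqref{eq:rung}, the sets $A_\ell$ are exactly the maximal sets of the form $A(n)$.

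\subsection*{Step 3: Pieces}
From now on, pieces are not punctured disks. An {\em encoding} is a triple $E=(a,b,A_\ell)$ with $|A_\ell|>2$. It determines a piece $\Delta(E)$. By Steps 1 and 2, $\Phi$ preserves encodings. For $E'=(a',b',A_{\ell'})$, write $E\to E'$ if $a\le a'$ and the maps $x\mapsto x\vee a'$ and $y\mapsto y\wedge b$ are inverse bijections between $A_\ell$ and $A_{\ell'}$. We claim that $\Delta(E)=\Delta(E')$ if and only if $E$ and $E'$ are equivalent under the relation generated by $\to$.

Suppose $E\to E'$. Let $\Delta=\Delta(E)$, let $c=\partial\Delta$, and let $x\in A_\ell$ cross $c$. The right side of $x\vee a'$ must meet $\Delta$. Otherwise $L(x)\cup\Delta$ would be a connected subset of $L(x\vee a')\cap L(b)$, and $(x\vee a')\wedge b$ would not be $x$.

Suppose that $a'$ crosses $c$, and replace $x$ by its image under a high power of the Dehn twist $\tw_c$. By annular projection, no multicurve that crosses $c$ is disjoint from both $x$ and $a'$. So $x\vee a'$ does not cross $c$. It then has $\Delta$ on its left, which we have just excluded. For the same reason $\Delta\not\subset L(a')$. Thus $\Delta$ lies in the band between $a'$ and $b'=b\vee a'$.

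Now $\tw_c$ fixes $a'$ and preserves $A_\ell$, so it preserves $A_{\ell'}$. By \eqref{eq:rung}, it fixes $\ell'$. Hence $c$ is disjoint from $\ell'$, and $\Delta\subset\Delta(E')$. The mirror argument gives the reverse inclusion.

For the converse, fix $\Delta$. Its encodings are the triples $E(a,t)=(a,a+\Delta,A_\ell)$, where $\Delta\subset R(a)$, $t$ is a tether from $a$ to $\Delta$, and $\ell$ is the rung that misses $\Delta$. Suppose that $a<a'$, that $\Delta\subset R(a')$, and that $t$ crosses $a'$ once, with terminal segment $t'$. Then $E(a,t)\to E(a',t')$: the two bijections move a cut between $a$ and $a'$ outside $\Delta$, and do not change it inside $\Delta$.

So we may extend the tethers of any two encodings to a common meridian $a$. By the fact about arcs in Section \ref{sec:labels}, it suffices to compare two disjoint, nonisotopic tethers $t_1,t_2$ from $a$. A neighborhood of $a\cup t_1\cup t_2\cup\partial\Delta$ is a four-holed sphere $N$. Call its two other boundary curves $c_1$ and $c_2$, so that $c_2$ borders the complementary component containing $x_+$. Let $c_0\subset N$ be a curve that separates $a\cup c_1$ from $c_2\cup\partial\Delta$ and crosses each $t_i$ once. Beyond $c_0$, the two tethers cobound a rectangle.

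If $c_1$ is separating, let $a'=c_0$. Otherwise let $a'$ be the band sum of $c_1$ and $c_0$ along an arc that runs outside $N$ from $c_1$ to $c_2$, and then inside $N$ to $c_0$, avoiding $t_1\cup t_2$. In both cases $a'>a$ is a meridian that each $t_i$ crosses once, and the terminal segments are isotopic. So $E(a,t_1)$ and $E(a,t_2)$ are equivalent, which proves the claim.

Thus $\Phi$ induces a bijection on pieces. It also preserves their positions:
\begin{itemize}
\item $\Delta$ lies to the right or left of a meridian if and only if that meridian is the first or second entry, respectively, of an encoding of $\Delta$.
\item Two pieces are disjoint if and only if they lie on opposite sides of some meridian.
\item $\Delta_1\subset\Delta_2$ if and only if every meridian disjoint from $\Delta_2$ is disjoint from $\Delta_1$. This holds because the meridians in $\Sigma-\Delta_2$ fill it.
\end{itemize}
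Every separating curve is a meridian or bounds a piece. So $\Phi$ induces an isomorphism between the graphs of separating curves. It preserves one-holed tori, since these are the minimal pieces for which $A_\ell$ contains a cut that is not a meridian.

\subsection*{Step 4: The homeomorphism}
Let $S\subset\Sigma$ be a finite type subsurface obtained from a band between meridians by removing disjoint pieces. Say it has genus $g$, and has $p\ge5$ boundary components and punctures in total. Every finite set of curves lies in such an $S$. The images of the two meridians and of the pieces bound a subsurface $S'\subset\Sigma'$, and $\Phi$ identifies the separating curves of $S$ with those of $S'$.

The largest number of disjoint separating curves in $S$ is $2g+p-3$, and the largest number of disjoint one-holed tori is $g$. So $S'$ has finite type, with the same $g$ and $p$. For $p\ge5$, every automorphism of the graph of separating curves is induced by a homeomorphism. This is due to Korkmaz \cite{Kor} for $g=0$ and to Kida \cite[Theorem 1.2]{Kida} for $g\ge1$. We obtain a homeomorphism between the interiors of $S$ and $S'$ that induces $\Phi$ on separating curves.

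Each nonseparating curve of $S$ is the only curve contained in both of two suitable one-holed tori. So these homeomorphisms agree on curves as $S$ grows, and they define an isomorphism between the curve graphs of $\Sigma$ and $\Sigma'$. Any such isomorphism is induced by a homeomorphism $f$ \cite{BDR,HMV}. Since $f$ agrees with $\Phi$ on meridians, and every cut is a meet of two meridians, $f$ induces $\Phi$.

Finally, our construction shows that a homeomorphism fixing every cut fixes every curve. It is then isotopic to the identity by the Alexander method \cite{HMV2}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
By Theorem \ref{thm:order} and Proposition \ref{prop:reconstruct}, there is a homeomorphism $f$ inducing $\Phi$. For a meridian $a$, the vertex $\varphi(a)$ is within $c$ of some $u\ge f(a)$ and of some $v\le f(a)$. Then $\delta(v,u)\le4c$, so \eqref{eq:dist} gives $d(\varphi(a),f(a))\le5c+1$.

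For uniqueness, a homeomorphism of $\Sigma$ that moves the vertices of $X$ a bounded distance fixes every cut, by Lemma \ref{lem:cones}(1). So it is isotopic to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Let $\theta\colon\Gamma\to X$ be a quasi-isometry with coarse inverse $\eta$. Countably many translates of a CB open set cover $\Gamma$, so we may take $\theta$ to be Borel. The maps $q_g(x)=\theta(g\eta(x))$ are quasi-isometries of $X$ with uniform constants, and $q_gq_{g'}$ is a bounded distance from $q_{gg'}$. By Theorem \ref{thm:graph}, each $q_g$ is within a uniform distance $C$ of a unique $\Theta(g)\in\mcg^\pm(\Sigma)$. Uniqueness makes $\Theta$ a homomorphism, and $g\mapsto\Theta(g)\alpha_0$ is a quasi-isometry.

By Lemma \ref{lem:cones}(1), $\Theta(g)a=b$ if and only if $q_g$ maps every vertex comparable to $a$ within $C$ of a vertex comparable to $b$. This is a Borel condition on $g$. As $\mcg^\pm(\Sigma)$ acts continuously and faithfully on $X$, the homomorphism $\Theta$ is Borel. So it is continuous by Pettis' theorem.
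\end{proof}

One more lemma is needed to rule out nondisplaceable subsurfaces in the target. We let $\Gamma$ act on $X$ through $\Theta$. Each element changes heights by a map of the form $n\mapsto\pm n+n_0$.

\begin{lemma}\label{lem:centralizer}
If $t\in\Gamma$ preserves heights and has open centralizer, then $\langle t\rangle$ is CB.
\end{lemma}

\begin{proof}
Suppose not, so that the vertices $\beta_n=t^n\alpha_0$ form an unbounded set at height zero. The elements that commute with $t$ and fix $\alpha_0$ form an open CB subgroup $\Gamma_0$, which fixes every $\beta_n$. By Rosendal's criterion \cite{Ros}, there is a finite symmetric set $F$ such that $\Gamma_0\cup F$ is a CB generating set.

Consider the wall $W=U_{\alpha_0}$ in $\calX$. As in Lemma \ref{lem:contain}, there are vertices with different labels that are as far from $W$ as we like. The orbit of $\alpha_0$ is coarsely dense. So there are internal elements $g,g'$ such that $g\alpha_0$ and $g'\alpha_0$ lie in $\calX-W$ and have different labels. Join these elements by a finite sequence $g=g_0,\dots,g_l=g'$, in which each $g_i^{-1}g_{i+1}$ lies in $F$ or in the ultrapower of $\Gamma_0$.

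The vertex $g_i\beta_n$ has the same height as $g_i\alpha_0$, and the vertices of $W$ of a given height form a bounded set. So there is a standard $n$ such that no $g_i\beta_n$ lies in $W$. In the sequence
\[
g\alpha_0,\ g_0\beta_n,\ g_1\beta_n,\ \dots,\ g_l\beta_n,\ g'\alpha_0,
\]
consecutive curves have finite intersection number. By (Y2) they all have the same label, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:groups} to $\Gamma=\mcg(\Sigma')$, which is not CB. The maps $n\mapsto\pm n+n_0$ form a metabelian group, so the second derived subgroup of $\Gamma$ preserves heights. If $\Sigma'$ had finite type, $\Gamma$ would be discrete and would contain a nonabelian free group. This contradicts Lemma \ref{lem:centralizer}.

Suppose that $\Sigma'$ has a nondisplaceable subsurface $S$. Enlarge $S$ so that it is connected and of high complexity. The mapping classes supported on $S$ include a free group of rank two whose nontrivial elements are pseudo-Anosov on $S$. Let $t$ be a nontrivial element of its second derived subgroup. Then $t$ preserves heights, and commutes with the open subgroup of classes that restrict to the identity on $S$. But $\langle t\rangle$ is unbounded for the length function constructed in \cite[Section 2]{MR}. This again contradicts Lemma \ref{lem:centralizer}.

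So $\Sigma'$ is an avenue surface. By Proposition \ref{prop:model} and Theorem \ref{thm:graph}, the given quasi-isometry corresponds to the map $X\to X'$ induced by a unique homeomorphism $f$. Under the orbit maps, conjugation by $f$ is a finite distance from this map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:countable}]
The first assertion is immediate from Theorem \ref{thm:main}. For the second, let $A$ be a nonempty set of positive integers. Take countably many copies of $\omega^n+1$ for each $n\in A$, and let the end space of $P$ be the one-point compactification of their disjoint union. Let the ends accumulated by genus be the added point and the top point of each copy.

The added point is the unique maximal end of $P$. It has stable neighborhoods and is heavy. By the remark after Proposition \ref{prop:model}, gluing copies of $P$ gives an avenue surface, and its end space is countable. The set $A$ can be recovered from this surface: it is the set of Cantor--Bendixson ranks of the ends that are isolated among the ends accumulated by genus. So there are continuum many such surfaces, and Theorem \ref{thm:main} applies.
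\end{proof}

\begin{thebibliography}{99}

\bibitem{BQR} A. Bar-Natan, Y. Qing and K. Rafi, \emph{The non-peripheral curve graph and divergence in big mapping class groups}, arXiv:2603.21560.

\bibitem{BV} A. Bar-Natan and Y. Verberne, \emph{Hyperbolicity of big mapping class groups}, arXiv:2611.37535.

\bibitem{BDR} J. Bavard, S. Dowdall and K. Rafi, \emph{Isomorphisms between big mapping class groups}, Int. Math. Res. Not. (2020).

\bibitem{K3} R. \.I. Baykur, R. Kirby and D. Ruberman, \emph{K3: A new problem list in low-dimensional topology}, Amer. Math. Soc., 2026.

\bibitem{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

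\bibitem{DHL} G. Domat, H. Hoganson and R. A. Lyman, \emph{Coarse geometry of homeomorphism groups: classifying countable Stone spaces}, arXiv:2607.01196.

\bibitem{DFV} M. G. Durham, F. Fanoni and N. G. Vlamis, \emph{Graphs of curves on infinite-type surfaces with mapping class group actions}, Ann. Inst. Fourier 68 (2018).

\bibitem{GRV} C. Grant, K. Rafi and Y. Verberne, \emph{Asymptotic dimension of big mapping class groups}, arXiv:2110.03087.

\bibitem{Ham} U. Hamenst\"adt, \emph{Geometry of the mapping class groups III: quasi-isometric rigidity}, arXiv:math/0512429.

\bibitem{HPW} S. Hensel, P. Przytycki and R. Webb, \emph{1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. 17 (2015).

\bibitem{HMV} J. Hern\'andez Hern\'andez, I. Morales and F. Valdez, \emph{Isomorphisms between curve graphs of infinite-type surfaces are geometric}, Rocky Mountain J. Math. 48 (2018).

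\bibitem{HMV2} J. Hern\'andez Hern\'andez, I. Morales and F. Valdez, \emph{The Alexander method for infinite-type surfaces}, Michigan Math. J. 68 (2019).

\bibitem{HQR} C. Horbez, Y. Qing and K. Rafi, \emph{Big mapping class groups with hyperbolic actions: classification and applications}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{Kida} Y. Kida, \emph{Automorphisms of the Torelli complex and the complex of separating curves}, J. Math. Soc. Japan 63 (2011).

\bibitem{KS} M. C. Kopreski and G. Shaji, \emph{Geometric models and asymptotic dimension for infinite-type surface mapping class groups}, arXiv:2508.06679.

\bibitem{Kor} M. Korkmaz, \emph{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999).

\bibitem{MR} K. Mann and K. Rafi, \emph{Large scale geometry of big mapping class groups}, Geom. Topol. 27 (2023); arXiv:1912.10914. Our definition of tameness is that of the preprint, as in \cite{SC}.

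\bibitem{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem{OQW} J. Oh, Y. Qing and X. Wu, \emph{The number of ends of big mapping class groups}, arXiv:2512.09776.

\bibitem{RS} K. Rafi and S. Schleimer, \emph{Curve complexes are rigid}, Duke Math. J. 158 (2011).

\bibitem{Ros} C. Rosendal, \emph{Coarse geometry of topological groups}, Cambridge Univ. Press, 2021.

\bibitem{Ros2} C. Rosendal, \emph{The geometrisation problem for topological groups}, arXiv:2605.23806.

\bibitem{SC} A. Schaffer-Cohen, \emph{Graphs of curves and arcs quasi-isometric to big mapping class groups}, Groups Geom. Dyn. 18 (2024); arXiv:2006.14760.

\bibitem{Wri} A. Wright, \emph{Spheres in the curve graph and linear connectivity of the Gromov boundary}, Commun. Amer. Math. Soc. 4 (2024); arXiv:2304.03004.

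\end{thebibliography}

\end{document}
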